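\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}[theorem]{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde O}

\title{Private Regression with Any Convex Loss\\ on Any Dataset in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time $(\eps,\delta)$-differentially private algorithm for $d$-dimensional regression with an arbitrary nonnegative convex loss on an arbitrary dataset. After $\tO(d/\eps^2)$ records are discarded, the total loss of its output is at most the non-private optimum plus $\gamma$. Norms, Lipschitz constants and $1/\gamma$ enter only through logarithms, and nothing is assumed about the distribution or the conditioning of the covariates. The dependence on $d$ is optimal up to logarithmic factors. The theorem covers least squares, logistic, quantile and hinge regression. Earlier efficient algorithms with comparable dependence on $d$ and on conditioning were designed for least squares on well-behaved data.

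The algorithm is a cutting-plane method in which every cut comes from one record and every record is used once. The iterate and the preconditioner stay hidden, and we show that the influence of one record on the entire run telescopes. As an application, resilience of the empirical minimizer suffices for efficient private estimation at the fast rate, with no sum-of-squares certificate.
\end{abstract}

\section{Introduction}

Regression is routinely run on medical, financial and demographic records. The covariates in such data are often skewed, nearly collinear or supported on rare categories, and the loss is often logistic, quantile or hinge. A non-private solver handles all of these cases in the same way: it minimizes a convex function, in time polynomial in the dimension and the bit complexity.

Private solvers are much more sensitive to the data. General methods for private convex optimization pay polynomially for the norms of the covariates and of the solution~\cite{CMS11,BST14}, and so, indirectly, for the condition number. Learning a preconditioner privately avoids this, but the known ways of doing so use about $d^{3/2}$ records or more~\cite{MKFI22,HKMN23}. The exponential mechanism~\cite{MT07} needs only about $d$ records for any bounded loss, and takes time exponential in $d$.

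Recent work obtains efficiency without a condition number for least squares. Brown et al.~\cite{BHH24} use a number of samples nearly linear in $d$ when all leverage scores and residuals are small, as they are for Gaussian data. Anderson, Bakshi, Majid and Tiegel~\cite{ABMT25} obtain pure privacy, robustness and the optimal dependence on $\eps$ for Gaussian covariates, from about $d^2$ samples. Both use the form of the squared loss and the regularity of the data. This leaves the following question.

\begin{quote}\centering
\emph{Can every convex regression problem be solved privately and efficiently,\\ at a cost of only about $d$ records?}
\end{quote}

\subsection{Our Results}

We show that it can. We first fix the notion of privacy and the problem.

\begin{definition}[Differential privacy~\cite{DMNS06}]
Two distributions $P,Q$ are \emph{$(\eps,\delta)$-close} if $P(S)\le e^\eps Q(S)+\delta$ and $Q(S)\le e^\eps P(S)+\delta$ for all events $S$. An algorithm is \emph{$(\eps,\delta)$-differentially private} (DP) if its output distributions are $(\eps,\delta)$-close on any two datasets that differ in one record.
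\end{definition}

\begin{problem}[Convex regression]\label{prob}
A dataset consists of $n$ records $(a_i,\ell_i)$, where $a_i\in\R^d$ has $\|a_i\|\le1$ and $\ell_i:\R\to[0,\infty)$ is convex and $1$-Lipschitz. The label is part of $\ell_i$, and both $a_i$ and $\ell_i$ are private. Write
\[
f_i(\theta)=\ell_i(\ip{a_i}{\theta}),\qquad F_A=\sum_{i\in A}f_i,\qquad F=F_{[n]},\qquad \OPT=\min_{\|\theta\|\le R}F(\theta).
\]
The goal is to find $\hat\theta\in\R^d$ whose \emph{trimmed loss} $F^{(K)}(\hat\theta)=\min_{|A|\ge n-K}F_A(\hat\theta)$ is at most $\OPT+\gamma$, with $K$ as small as possible.
\end{problem}

Some trimming is unavoidable, since a few records may be the only ones that constrain a direction.

\begin{theorem}[Private convex regression]\label{thm:main}
Let $\eps,\delta,\beta,\gamma\in(0,1)$ and $R\ge1$. There is an $(\eps,\delta)$-DP algorithm with expected running time $\mathrm{poly}(n,d,\log\frac{R}{\gamma\delta\beta})$ such that, on every dataset with $\OPT\le nR$, with probability at least $1-\beta$ its output satisfies
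\[
F^{(K)}(\hat\theta)\le\OPT+\gamma,\qquad\text{where}\qquad K=\frac{d}{\eps^2}\cdot\mathrm{polylog}\frac{nR}{\gamma\delta\beta}.
\]
\end{theorem}

The factor in front of $\OPT$ is exactly one. The normalizations in Problem~\ref{prob} cost only logarithms, because rescaling changes only $R$ and $\gamma$.

Global Lipschitz continuity is not essential either. Suppose $|\ell_i'|\le U$ wherever $\ell_i\le\OPT+\gamma$. Run the algorithm on the largest convex $U$-Lipschitz minorant of each $\ell_i$. A record that is kept has minorant value at most $\OPT+\gamma$, and there the minorant equals $\ell_i$. For least squares, any public bound $U\ge2\sqrt{\OPT+\gamma}$ will do.

\begin{remark}[On optimality]
Every private algorithm needs $K=\Omega(d/\eps)$, even when $\OPT=0$ (Proposition~\ref{prop:lb}). So Theorem~\ref{thm:main} is tight up to logarithms in $d$, and we leave a factor $1/\eps$ open. We have not optimized the logarithms: the proof gives exponent $34$. The theorem does not subsume~\cite{ABMT25}, whose Gaussian estimator also has pure privacy and robustness. Nor does it conflict with the $d^2$ barrier discussed there, which concerns exponentially small $\delta$ and $\beta$.
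\end{remark}

The theorem gives a learning guarantee for every distribution. Throughout, $\tO$ hides factors polylogarithmic in $n$, $R$ and the inverse accuracy, privacy and failure parameters.

\begin{corollary}[Distribution-free learning]\label{cor:learn}
Let the records be i.i.d. Suppose some $\theta^*$ with $\|\theta^*\|\le R$ has loss at most $h\le R$ almost surely, and expected loss $r^*$. A polynomial-time $(\eps,\delta)$-DP algorithm finds, with probability $1-\beta$, a vector $\hat\theta$ whose loss on a fresh record satisfies
\[
\E\min\{f(\hat\theta),h\}\le r^*+\tO\Big(\sqrt{\frac{r^*hd}{n}}+\frac{hd}{\eps^2n}\Big).
\]
A variant achieves $r^*+\tO\big(\sqrt{r^*hd/(\eps n)}+hd/(\eps n)\big)$.
\end{corollary}

The square-root term in the first bound is the usual non-private rate. Table~\ref{tab} compares the scope of Theorem~\ref{thm:main} with earlier work.

\begin{table}[h]\centering\small
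\begin{tabular}{llllll}
\toprule
Paper & Loss & Data & Records & Needs conditioning? & Poly-time?\\
\midrule
\cite{MT07} & any bounded & arbitrary & $d$ & No & No\\
\cite{CWZ20} & smooth GLM & regular design & $d$ & Yes & Yes\\
\cite{LJK23} & squared & light tails & $d$ & Yes & Yes\\
\cite{BHH24} & squared & small leverage, residuals & $d$ & No & Yes\\
\cite{ABMT25} & squared & Gaussian & $d^2$ & No & Yes\\
\cite{ENNV25} & feasibility & positive margin & $d^2$ & No & Yes\\
Theorem~\ref{thm:main} & any convex & arbitrary & $d$ & No & Yes\\
\bottomrule
\end{tabular}
\caption{Dependence on $d$ of the number of records needed or discarded, omitting logarithms and all other parameters.}\label{tab}
\end{table}

\subsection{Application: Resilience Implies Efficient Privacy}

The reductions from robustness to privacy in~\cite{HKMN23,ABMT25} rest on sum-of-squares certificates for the data. Iterating Theorem~\ref{thm:main} shows that resilience itself is enough. Here the losses may take negative values.

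\begin{definition}[Resilience]
Let $\theta^*$ minimize $F$ over $\R^d$, and put $\mathcal E(\theta)=F(\theta)-F(\theta^*)$. The dataset is \emph{$(K,\alpha)$-resilient} if, for all $\theta$ and all sets $\mathcal T$ of at most $K$ records,
\[
\sum_{i\in\mathcal T}|f_i(\theta)-f_i(\theta^*)|\le\tfrac1{32}\mathcal E(\theta)+\alpha .
\]
\end{definition}

\begin{theorem}[Private estimation under resilience]\label{thm:res}
Given $\alpha>0$, there is a polynomial-time $(\eps,\delta)$-DP algorithm and a $K=\tO(d/\eps^2)$ with the following property. On every $(K,\alpha)$-resilient dataset with $\|\theta^*\|\le R$, the output satisfies $\mathcal E(\hat\theta)\le32\alpha$ with probability $1-\beta$.
\end{theorem}

No record is discarded in this bound. For subgaussian covariates with unknown second-moment matrix $\Sigma$, and any Lipschitz loss with quadratic growth, it gives $\|\Sigma^{1/2}(\hat\theta-\theta^*)\|=\tO(d/(\eps^2n))$ (Corollary~\ref{cor:fast}). As $n$ grows, this becomes negligible next to the sampling error $\sqrt{d/n}$.

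\section{Technical Overview}

A private cutting-plane method that publishes its cuts must average many records in each one, and pays for composition over at least $d$ cuts. We instead take each cut from a single record and publish none of them.

\subsection{Cuts from Single Records}

\paragraph{Newton steps with forgetting.} Consider first a system of linear inequalities with a solution $\theta^*$. Maintain an iterate $\theta$ and a matrix $H$. When an inequality is violated, scale its normal $g$ so that $g^\top H^{-1}g$ equals a small number $\tau$. Then add $gg^\top$ to $H$ and move by $H^{-1}g$. This is the online Newton step~\cite{HAK07}. We call the term $gg^\top$ a \emph{spring}. Its stretch $v(\theta)$ is the displacement along $g$ since it was added. Old springs slow the method down, so we release a spring once $|v|$ reaches a small constant.

\paragraph{Counting cuts.} Apart from a regularizer, the potential is
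\[
\sum_j\Big[(1-v_j(\theta))\,v_j(\theta^*)+\tfrac12v_j(\theta)^2\Big].
\]
Every term is nonnegative for valid cuts. A cut raises the potential by $O(\tau)$, and releasing a stretched spring lowers it by a constant. Hence most springs are never released. Each of those adds $\Omega(\tau)$ to $\log\det H$, so there are only $\tO(d/\tau)$ cuts. We can therefore afford to discard every record that supplies one.

\subsection{Hiding the Trajectory}

\paragraph{Influence telescopes.} All decisions are random, with probabilities that vary smoothly with the state. Fix the decisions about the other records, and let $e$ be the change in $\theta$ caused by one record $x$. A decision about a spring $g$ reveals roughly $\ip ge^2$ nats about $x$. The same decision reduces $e^\top He$ by roughly $\ip ge^2$, whether the spring is added or released. So the leakage does not grow with the number of decisions.

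\paragraph{Ledgers.} The record $x$ also changes $H$ through its own spring, and this keeps feeding $e$. The amount fed is governed by the total variation of the leverage of that spring. Each spring therefore keeps a \emph{ledger} of the increases in its leverage, and is weakened when the ledger is large. The ledgers depend on $x$ as well, but this second-order leakage is bounded by the ledger of $x$ itself. We halve springs instead of deleting them, which keeps leverage small even when many springs fail together.

\subsection{From Feasibility to Optimization}

\paragraph{Variance reduction.} When $\OPT>0$, a cut from one record need not be valid. We publish a noisy snapshot of $\theta$, let all records push with their gradients at the snapshot, and sample cuts in proportion to how much each gradient has since changed. This is the idea of SVRG~\cite{JZ13}. The expected invalidity of the cuts is at most the Bregman divergence from the snapshot to $\theta^*$, and we show that this divergence shrinks by a constant factor from one snapshot to the next. Only polylogarithmically many snapshots are published.

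\paragraph{A moving optimum.} Discarding records changes the minimizer, and the argument above can then fail. But it fails only if the optimal value has dropped, which gives us slack. Each such failure increases the slack by a constant factor, so logarithmically many restarts suffice.

\section{Related Work}

\paragraph{Private regression.} Gradient methods for least squares use nearly linearly many samples but depend on the condition number~\cite{VTJ22,LJK23}. The stable filters of~\cite{BHS23,KDH23,BHH24} remove this dependence for mean estimation and least squares. They introduced the use of a hidden preconditioner with small leverage scores, which we also rely on. Their guarantees apply to data with few or no outliers. The bound of~\cite{BHH24} contains a term $d/\eps^2$, as ours does. For generalized linear models, see~\cite{CWZ20,ABL21,MKFI22,CLRS25}, which use smoothness or distributional assumptions. Dimension-free bounds~\cite{JT14} are polynomial in the norms. General reductions from robustness to privacy~\cite{AUZ23} are not efficient. We know of no earlier polynomial-time algorithm for Problem~\ref{prob} with $K$ nearly linear in $d$.

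\paragraph{Private linear programming.} Feasibility with a positive margin corresponds to hinge losses with $\OPT=0$. Kaplan et al.~\cite{KMMST25} solve it efficiently while violating $\mathrm{poly}(d)$ constraints, and Ene et al.~\cite{ENNV25} reduce this to $\tO(d^2/\eps)$. See~\cite{Perc26} for a further development. These works also treat systems with no margin exactly, which we do not.

\paragraph{Techniques.} Discarding old cuts and measuring progress by a determinant go back to Vaidya~\cite{Vai96}. Non-private cutting-plane methods with nearly linearly many cuts and quadratic work per cut are known~\cite{JLSW20,Quad26}, and we claim nothing new for that problem. Charging a sequence of exponential mechanisms along the realized path follows Gupta et al.~\cite{GLMRT10}. Retiring a record when its own privacy loss is large follows~\cite{FZ21,KMS21}. The difference here is that a record's loss depends on the hidden state, so the accounting must itself be private. The term resilience is from~\cite{SCV18}.

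\section{Preliminaries}

\subsection{Notation and Parameters}

We write $\|v\|_H^2=v^\top Hv$ and $y_-=\max\{-y,0\}$, and fix a subgradient $\ell_i'$ of each loss. We work with exact real arithmetic, including elementary functions and Gaussian distributions, and with oracles for $\ell_i$ and $\ell_i'$.

Replacing $\ell(u)$ by $\frac2\gamma\ell(\frac\gamma2u)$ and $R$ by $2R/\gamma$, it suffices to prove Theorem~\ref{thm:main} with additive error $2$. Let $L=\log\frac{enR}{\delta\beta}$, let $C$ be a large absolute constant, and let $C'$ be a constant much larger than $C$. Set
\begin{gather*}
J=\lceil CL\rceil,\qquad \rho_m=R(4n^2)^{m-1},\qquad T=1+\lceil\log_2(2n\rho_J)\rceil,\qquad B=\lceil C'L^2\rceil,\\
\eta=10^{-4},\qquad \zeta=10\eta,\qquad \tau=\eps^2B^{-13},\qquad b=B^{-2},\qquad \lambda=B^2,\qquad M=n^2,\\
N_0=200\,dB/\tau,\qquad N=24\,TN_0/\eta^2,\qquad K_0=JT(4N+1),\qquad K=2K_0 .
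\end{gather*}
Then $T\le B$, $JT\le B^2$ and $K=O(dL^{34}/\eps^2)$. If $n\le K$, any output is correct. So we assume $n>K$, which gives
\begin{equation}\label{eq:sizes}
d,\ B,\ 1/\tau,\ N_0,\ JT\le n\qquad\text{and}\qquad n,\ \rho_{J+1},\ 1/\delta,\ 1/\beta\le e^{B/1000}.
\end{equation}
Constants in $O(\cdot)$ do not depend on $C'$ in Section~\ref{sec:main}.

\subsection{Tilting a Random Process}

Let $P$ be the law of a process with boundedly many steps. A \emph{tilt} of $P$ is obtained as follows. At each step, depending on the history, choose a set $\Omega$ of outcomes and a function $\Delta$ that vanishes outside $\Omega$. Multiply the probabilities in $\Omega$ by $e^\Delta$, and rescale them so that the probability of $\Omega$ is unchanged.

\begin{lemma}\label{lem:tilt}
If $\sum\Delta^2\le\omega^2\le1/16$ along every path, then $P$ and its tilt $\tilde P$ are $(\eps,2e^{-\eps/(4\omega)})$-close for every $\eps>0$.
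\end{lemma}
\begin{proof}
Let $t=1/(2\omega)\ge2$. In one step, let $\bar\Delta$ be the mean of $\Delta$ under $P$ conditioned on $\Omega$. By Jensen's inequality, the likelihood ratio of the step is at most $e^{\Delta-\bar\Delta}$ on $\Omega$. It equals $1$ elsewhere. Since $e^{y-y^2}\le1+y$ for $|y|\le1/2$,
\[
\E_P\big[e^{t(\Delta-\bar\Delta)-t^2\Delta^2}\mid\Omega\big]\le(1+t\bar\Delta)e^{-t\bar\Delta}\le1 .
\]
Multiplying over the steps gives $\E_P(d\tilde P/dP)^t\le e^{1/4}$. Hence $\tilde P(d\tilde P/dP>e^\eps)\le2e^{-(t-1)\eps}$, and $t-1\ge1/(4\omega)$. The other direction follows because $P$ is the tilt of $\tilde P$ by $-\Delta$.
\end{proof}

\section{Private Regression with Convex Losses}\label{sec:main}

We describe the algorithm, establish its invariants, and then prove utility and privacy.

\subsection{The Algorithm}

The algorithm runs in rounds. It keeps a hidden set $A$ of \emph{unspent} records, which starts as $[n]$ and only shrinks. A round is given a public snapshot $\theta^0$, a step size $0<c\le N_0$ and a radius $\rho\le\rho_J$. For $i\in A$, let
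\[
u_i^0=\ip{a_i}{\theta^0},\qquad z_i=\ell_i'(u_i^0),\qquad \lin_i(u)=\ell_i(u_i^0)+z_i(u-u_i^0).
\]

\paragraph{State.} The state of a round consists of $A$, an iterate $\theta$ and a list of $Z$ springs. Spring $j$ has an affine function $v_j$ with gradient $g_j$, a \emph{level} $k_j\in\{0,\dots,B\}$, a weight $w_j=2^{-k_j}$ and a \emph{ledger} $\Lambda_j$. Define
\[
H=\rho^{-2}I+\sum_jw_jg_jg_j^\top,\qquad
E_j=w_j\Big(\frac{v_j(\theta)^2}{\eta^2}+\frac{\Lambda_j}{40\tau}\Big),\qquad
\Pi_j=E_j-\frac{k_j}{B}.
\]
We call $\Pi_j$ the \emph{priority} of the spring. For $i\in A$ with $a_i\ne0$, put
\[
h_i=\|a_i\|_{H^{-1}}/\sqrt\tau,\qquad \chi_i=\eta c|z_i|h_i .
\]
Let $\mu_i$ be the law of the \emph{mark} $(u,s)$ given by
\[
u=\ip{a_i}\theta+bh_i\xi_1,\qquad s=h_ie^{b\xi_2},
\]
where $\xi_1,\xi_2$ are independent standard Gaussians. Records with $a_i=0$ take no actions.

To \emph{insert} record $i$ with mark $(u,s)$ and sign $\sigma\in\{\pm1\}$, do the following. Remove $i$ from $A$. Create a spring with $v(\theta)=\sigma(\ip{a_i}\theta-u)/s$, gradient $g=\sigma a_i/s$, level $0$ and ledger $2\tau$. Then, with $H_+=H+gg^\top$, move
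\[
\theta\leftarrow\theta+(1-v(\theta))H_+^{-1}g .
\]

\begin{algo}[One round]\label{alg:round}
Start with $\theta=0$ and no springs, and draw $I^*$ uniformly from $[M]$. Repeatedly choose one of the following actions with probability proportional to its weight. End after a halt or after the $M$-th tick.
\begin{description}
\item[Tick.] The weight is $1$. If this is tick number $I^*$, first publish a sample from $\mathcal N(\theta,\frac{b^2}\tau H^{-1})$. Then set $\theta\leftarrow\theta-\frac cMH^{-1}\sum_{i\in A}z_ia_i$.
\item[Cut $(i,u,s)$.] The weight is $\frac{c}{(1-\zeta)M}\,s\,|\ell_i'(u)-z_i|\,d\mu_i(u,s)$. Insert $i$ with sign $-\mathrm{sign}(\ell_i'(u)-z_i)$.
\item[Guard $(i,u,s)$.] The weight is $\min\{\chi_i,2\}^\lambda\,d\mu_i(u,s)$. Insert $i$ with sign $-\mathrm{sign}(z_i\lin_i(u))$, where $\mathrm{sign}(0)=1$.
\item[Halve $j$,] available if $k_j<B$. The weight is $e^{\lambda(\Pi_j-1)}$. Let
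\[
p=\sqrt{w_j}\,g_j,\qquad r=H^{-1}p\big/\sqrt{2-p^\top H^{-1}p}.
\]
Add $\ip{g_l}r^2$ to $\Lambda_l$ for every spring $l$, including $j$. Then increase $k_j$ by one. The iterate does not move.
\item[Halt.] The weight is $e^{\lambda(Z/N-2)}$.
\end{description}
\end{algo}

A halving replaces $H$ by $H-\frac12pp^\top$, and hence $H^{-1}$ by $H^{-1}+rr^\top$. Note that $p^\top H^{-1}p\le1$. Ticks, cuts and guards are called \emph{moves}. Guards remove records whose gradients would have too much influence on a tick.

\begin{algo}[Private regression]\label{alg:main}
For $m=1,\dots,J$, run the following \emph{sweep}. Set $\theta^0=0$. For $t=1,\dots,T$, run a round with radius $\rho_m$ and step size $c=N_0/G_t$, where $G_t=2^{T-t}$. If the round publishes a vector, make it the new $\theta^0$. After the last sweep, privately select one of the published vectors as in Section~\ref{sec:proof}.
\end{algo}

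Each record is inserted at most once, and each spring is halved at most $B$ times. So every run has at most $JT(M+2)+n(B+1)\le e^{B/100}$ steps.

\subsection{Regular Histories}

A state is \emph{quiet} if $Z\le4N$ and all priorities are at most $3$. It is \emph{calm} if in addition all $\chi_i\le2$. A mark is \emph{central} if $|\xi_1|,|\xi_2|\le B$.

\begin{definition}
The following actions are \emph{regular}:
\begin{itemize}
\item a tick in a calm state;
\item a cut in a calm state, with a central mark and $s\ge e^{-B/10}$;
\item a guard in a quiet state, with a central mark and $\chi_i\ge1/2$;
\item a halving of $j$ with $\Pi_j\ge1/2$ and $\Pi_j\ge\max_l\Pi_l-1/B$;
\item a halt with $Z\ge N$.
\end{itemize}
A history is regular if all its actions are. A \emph{thin cut} is a cut that is regular except that $s<e^{-B/10}$.
\end{definition}

An insertion with a central mark satisfies, in the state just before it,
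\begin{equation}\label{eq:insert}
\tau/2\le g^\top H^{-1}g\le2\tau,\qquad |v(\theta)|\le2/B .
\end{equation}
A regular guard has $s\ge h_i/2\ge1/(4\eta c)$. So every regular insertion has $\|g\|\le e^{B/10}$.

\begin{lemma}[Invariants]\label{lem:inv}
After a regular history of a round, possibly followed by one thin cut, every spring satisfies
\[
g_j^\top H^{-1}g_j\le\Lambda_j,\qquad E_j\le10,
\]
and $\|\theta\|\le2n^2\rho$. In particular, $w_j\Lambda_j\le400\tau$.
\end{lemma}
\begin{proof}
The first bound holds at insertion by~\eqref{eq:insert}. Later insertions decrease its left side, and halvings increase both sides equally.

A regular tick moves $\theta$ by at most $\frac cM\sum_i|z_i|h_i\sqrt\tau\le2\sqrt\tau/(\eta n)$ in the $H$-norm. An insertion moves it by at most $2\sqrt\tau$ in the $H_+$-norm. Both bounds are at most $\eta/10$. There are at most $2n^2$ moves and $H\succeq\rho^{-2}I$, so $\|\theta\|\le2n^2\rho$.

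Before a move we have $E_j\le\Pi_j+1\le4$. Since $w_jg_jg_j^\top\preceq H$, the move changes $\sqrt{w_j}v_j/\eta$ by at most $1/10$. A new spring has $E_j\le1$. So all priorities are at most $4$ after a move.

Now split a run of consecutive halvings into phases. A phase ends just before some spring would be halved for the second time in that phase. Suppose all priorities are at most $4$ at the start of a phase, and mark the values at that time by a superscript $0$. Throughout the phase $H\succeq H^0/2$. The increase in $\Lambda_j$ equals the increase in $g_j^\top H^{-1}g_j$, which is at most $g_j^\top(H^0)^{-1}g_j\le\Lambda_j^0$. Thus $E_j\le2E_j^0\le10$.

A spring that was already halved in the phase has $E_j\le E_j^0$, and hence $\Pi_j\le4-1/B$. When such a spring is chosen again, regularity gives $\max_l\Pi_l\le4$. So the next phase also starts with all priorities at most $4$.
\end{proof}

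\begin{lemma}\label{lem:reg}
After a regular history of a round, the next action is irregular with probability at most $e^{-B/20}$. Hence the whole run is regular except with probability $e^{-B/25}$.
\end{lemma}
\begin{proof}
We have $|v_j|\le1+4n^2\rho\|g_j\|$ and $\Lambda_j\le2\tau+nB\rho^2\|g_j\|^2$. By~\eqref{eq:sizes}, a spring of level $B$ has $E_j\le2^{-B}e^{B/3}<1$, so its priority is negative. Every spring of positive priority can therefore be halved.

The total weight is at least $1$. Since $h_i\le\rho/\sqrt\tau$ and $|\ell_i'-z_i|\le2$, the cuts have total weight at most $e^{B/10}$. So the moves have total weight at most $1+e^{B/10}+n2^\lambda\le e^\lambda$. We go through the ways in which an action can be irregular.
\begin{itemize}
\item If the state is not quiet, a halving or the halt has weight at least $e^{2\lambda}$. Moves then have probability at most $e^{-\lambda}$.
\item If it is quiet but not calm, the guards have weight at least $2^\lambda$. Ticks and cuts then have probability at most $e^{B}2^{-\lambda}$.
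\item Cuts with $s<e^{-B/10}$ have total weight at most $3e^{-B/10}$. Cuts with non-central marks have total weight at most $e^{-B^2/5}$, by Cauchy--Schwarz and the Gaussian tail bound.
\item Guards with $\chi_i<1/2$ have total weight at most $n2^{-\lambda}$. Non-central marks carry at most a $4e^{-B^2/2}$ fraction of the weight of the guards.
\item An irregular halving has weight at most $e^{-\lambda/2}$, or at most $e^{-B}$ times the weight of another halving. An irregular halt has weight at most $e^{-\lambda}$.
\end{itemize}
Summing gives the first claim, and a union bound over the steps gives the second.
\end{proof}

\subsection{Utility}

We begin with a deterministic inequality. Give each spring a probability distribution of stretches as follows. Each halving of spring $j$ freezes mass $w_j/2$ at the value that $v_j(\theta)$ has at that moment. The remaining mass $w_j$ sits at the current value of $v_j(\theta)$. Let $\bar v_j$ and $\overline{v_j^2}$ be the first and second moments of this distribution. Since $E_j\le10$,
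\begin{equation}\label{eq:vbar}
|\bar v_j|\le\sqrt{10}\,\eta\Big(1+\tfrac12\sum_{k\ge0}2^{-k/2}\Big)\le\zeta .
\end{equation}

\begin{lemma}[Potential]\label{lem:pot}
Let $\|\theta^*\|\le\rho$ and $v_j^*=v_j(\theta^*)$. After a regular history of a round, possibly followed by one thin cut,
\[
\frac{\eta^2}{64}Z+\sum_j(1-\bar v_j)v_j^*+\frac cM\sum_{\text{ticks}}\ \sum_{i\in A}z_i\ip{a_i}{\theta-\theta^*}\le\frac{dB}\tau .
\]
In the last sum, $A$ and $\theta$ are taken just before the tick.
\end{lemma}
\begin{proof}
Consider
\[
\Gamma=\frac{\|\theta-\theta^*\|^2}{2\rho^2}+\sum_j\Big[(1-\bar v_j)v_j^*+\tfrac12\overline{v_j^2}\Big].
\]
Initially $\Gamma\le1/2$, and a halving does not change it. As a function of the current iterate, $\Gamma$ is quadratic with gradient $H(\theta-\theta^*)$ and Hessian $H$.

A tick changes $\Gamma$ by $-\frac cM\sum_{i\in A}z_i\ip{a_i}{\theta-\theta^*}$ plus a second-order term. These second-order terms sum to at most $M\cdot2\tau/(\eta n)^2\le1/2$.

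An insertion with $v=v(\theta)$ first adds $(1-v)v^*+v^2/2$. The step then adds $(1-v)(v-v^*)+\frac12(1-v)^2g^\top H_+^{-1}g$. By~\eqref{eq:insert}, the total is at most $3/B$. Therefore
\begin{equation}\label{eq:gamma}
\sum_j\Big[(1-\bar v_j)v_j^*+\tfrac12\overline{v_j^2}\Big]+\frac cM\sum_{\text{ticks}}\sum_{i\in A}z_i\ip{a_i}{\theta-\theta^*}\le1+\frac{3Z}B .
\end{equation}

It remains to show that many springs were stretched. Call a spring \emph{fresh} if it was never halved and does not come from the thin cut. Add the fresh springs to $\rho^{-2}I$ in their order of insertion. The matrix to which a spring is added is at most the matrix $H$ at the time of its insertion. So by~\eqref{eq:insert}, each multiplies the determinant by at least $1+\tau/2$. In total the determinant grows by a factor at most $(1+n\rho^2e^{B/5})^d\le e^{dB}$. Hence there are at most $4dB/\tau$ fresh springs.

Next, insertions raise $\log\det H$ by at most $2\tau Z$ in total, and $\log\det H$ never falls below its initial value. A halving lowers it by
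\[
-\log(1-\tfrac12p^\top H^{-1}p)\ge\tfrac12p^\top H^{-1}p\ge\tfrac12\|r\|_H^2 .
\]
The same halving adds at most $\sum_lw_l\ip{g_l}r^2\le\|r\|_H^2$ to the ledgers of the springs of level $0$. So springs receive at most $4\tau Z$ in total while at level $0$. At most $Z/2$ of them have $\Lambda_j\ge10\tau$ at their first halving.

At its first halving a spring has $E_j\ge1/2$. If $\Lambda_j<10\tau$, this forces $v_j^2\ge\eta^2/4$, and so $\frac12\overline{v_j^2}\ge\eta^2/16$ from then on. Thus
\[
\sum_j\tfrac12\overline{v_j^2}\ge\frac{\eta^2}{16}\Big(\frac Z2-\frac{4dB}\tau-1\Big).
\]
Substitute this in~\eqref{eq:gamma} and use $3/B\le\eta^2/64$.
\end{proof}

Now fix a sweep, with radius $\rho$, and condition on everything before it. Let $\theta^*$ minimize $F_A$ over the ball of radius $\rho$, for the set $A$ at the start of the sweep. Let $V$ be the minimum value. Losses are nonnegative and $\rho\ge R$, so $0\le V\le\OPT$. Define the \emph{slack}
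\[
S=\OPT+1-V\in[1,nR+1].
\]
The sweep \emph{collapses} if at some time $\min_{\|\theta\|\le4n^2\rho}F_A(\theta)<V-S/200$. A published vector $\tilde\theta$ is \emph{good} if $F_A(\tilde\theta)\le\OPT+1$ for the set $A$ at the time of publication.

\begin{lemma}[One sweep]\label{lem:sweep}
With probability at least $1/2$, the sweep collapses or publishes a good vector.
\end{lemma}
\begin{proof}
Assume that it has not collapsed at the start. Put $u_i^*=\ip{a_i}{\theta^*}$. For a vector $\theta$ with $u_i=\ip{a_i}\theta$, define
\[
D_A(\theta)=\sum_{i\in A}\big[\ell_i(u_i^*)-\ell_i(u_i)-\ell_i'(u_i)(u_i^*-u_i)\big],\qquad
Y_A(\theta)=\max\{F_A(\theta)-V,0\}+D_A(\theta).
\]
Every term of $D_A$ is nonnegative.

\paragraph{Stopping.} For the analysis, stop just \emph{after} a thin cut, or just after a regular cut that causes a collapse. Stop just \emph{before} any other irregular action, before a halt, and before a guard that would cause a collapse. Below we count only actions executed by this stopped process, so Lemma~\ref{lem:pot} applies to each round. In a calm state, the stopped process executes the tick and every cut with a central mark, if chosen. In any other state it executes neither. Let $W$ be the weight measure on cuts. The tick has weight $1$, so for any integrable function $\varphi$ of the state and the cut,
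\begin{equation}\label{eq:comp}
\E\sum_{\text{cuts}}\varphi=\E\sum_{\text{ticks}}\int_{\text{central}}\varphi\,dW .
\end{equation}
Consider one round, conditioned on its start. Let $D=D_A(\theta^0)$ at that time, and let $D_i=\ell_i(u_i^*)-\lin_i(u_i^*)$ be the $i$-th term of $D$. We bound the terms of Lemma~\ref{lem:pot} from below.

\paragraph{Guards.} The sign of a guard points from $u$ towards the zero of $\lin_i$. Also $|z_i|s\ge1/(3\eta c)$, because $\chi_i\ge1/2$. Therefore
\[
v^*\ge-\frac{|\lin_i(u_i^*)|}{|z_i|s}\ge-3\eta c\,\big(\ell_i(u_i^*)+D_i\big).
\]
No collapse has occurred after the last executed guard. So the values $\ell_i(u_i^*)$ of the guarded records sum to at most $S/200$. By~\eqref{eq:vbar}, the guards contribute at least $-6\eta c(S/200+D)$ to $\sum_j(1-\bar v_j)v_j^*$.

\paragraph{Cuts and ticks.} By~\eqref{eq:vbar}, a cut contributes at least $\varphi=(1-\zeta)v^*-2\zeta(v^*)_-$. With $y_i=\ell_i'(u)-z_i$, we have $s|y_i|v^*=y_i(u-u_i^*)$. The function $\ell_i-\lin_i$ is convex and nonnegative, and has subgradient $y_i$ at $u$. Hence $y_i(u_i^*-u)\le D_i$, and
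\[
\int\varphi\,dW\ge\frac cM\Big(\sum_{i\in A}\E_{\mu_i}\big[y_i(u-u_i^*)\big]-\frac{2\zeta}{1-\zeta}D\Big).
\]
Restricting to central marks changes the integral by at most $1/(2M)$, by~\eqref{eq:sizes} and the Gaussian tail bound.

Let $\tilde\theta\sim\mathcal N(\theta,\frac{b^2}\tau H^{-1})$. Then $\ip{a_i}{\tilde\theta}$ has the law of $u$ under $\mu_i$, and its mean is $\ip{a_i}\theta$. Adding the term that the tick itself contributes gives
\[
\sum_{i\in A}\Big(\E_{\mu_i}\big[y_i(u-u_i^*)\big]+z_i\ip{a_i}{\theta-\theta^*}\Big)
=\E\big[F_A(\tilde\theta)-F_A(\theta^*)+D_A(\tilde\theta)\big].
\]
We have $F_A(\theta^*)\le V$. Except with probability $e^{-B^2/2}$, we also have
\[
\|\tilde\theta\|\le2n^2\rho+\sqrt n\,\rho(\sqrt d+B)\le4n^2\rho ,
\]
and then $F_A(\tilde\theta)\ge V-S/200$. In any case $F_A(\tilde\theta)\ge V-nR$. So the expectation above is at least $\E Y_A(\tilde\theta)-S/200-1/(2c)$.

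Let $Y$ be the value of $Y_A$ at the published vector, or $0$ if the process stops before publication. Since $I^*$ is uniform and independent of the actions, $\E Y=\frac1M\E\sum_{\text{ticks}}\E[Y_A(\tilde\theta)\mid\text{state}]$. Take expectations in Lemma~\ref{lem:pot} and use~\eqref{eq:comp}. As $\frac{2\zeta}{1-\zeta}+6\eta\le\frac1{100}$, we obtain
\begin{equation}\label{eq:round}
\frac{\eta^2}{64}\E Z+c\,\E Y\le\frac{2dB}\tau+\frac c{100}(S+D).
\end{equation}

\paragraph{Iterating.} Write $Z^{(t)},Y^{(t)},D^{(t)}$ for these quantities in round $t$, with value $0$ if the process stops before that round. Then $D^{(1)}\le2n\rho\le G_1$, and $D^{(t+1)}\le Y^{(t)}$. Since $G_T=1\le S\le G_1$, there is a $t^*$ with $S/2<G_{t^*}\le S$. For $t\le t^*$, dividing~\eqref{eq:round} by $c=N_0/G_t$ gives
\[
\frac{\eta^2G_t}{64N_0}\E Z^{(t)}+\E Y^{(t)}\le\frac{3G_t+\E D^{(t)}}{100}.
\]
By induction, $\E D^{(t)}\le G_t$, $\E Y^{(t)}\le G_t/25$ and $\E Z^{(t)}\le3N_0/\eta^2$ for all $t\le t^*$.

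A regular halt needs $Z^{(t)}\ge N$. So the process is stopped by one in the first $t^*$ rounds with probability at most $1/8$. It meets an irregular action with probability at most $e^{-B/25}$. Finally, $Y^{(t^*)}>S$ with probability at most $1/25$. Outside these events, either the sweep collapses, or round $t^*$ publishes a vector with $F_A(\tilde\theta)\le V+S=\OPT+1$.
\end{proof}

\begin{corollary}\label{cor:util}
With probability at least $1-\beta/2$, some published vector satisfies $F^{(K_0)}(\tilde\theta)\le\OPT+1$.
\end{corollary}
\begin{proof}
The set $A$ shrinks and $\rho_{m+1}=4n^2\rho_m$. So the slack never decreases from one sweep to the next, and a collapse multiplies it by at least $1+1/200$. It stays in $[1,nR+1]$, so at most $400L$ sweeps collapse.

By Lemma~\ref{lem:sweep}, the number of sweeps that collapse or publish a good vector stochastically dominates $\mathrm{Bin}(J,1/2)$. For large $C$, it exceeds $400L$ with probability $1-\beta/4$, and then a good vector is published. A regular run spends at most $4N+1$ records per round, hence at most $K_0$ in total. Lemma~\ref{lem:reg} completes the proof.
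\end{proof}

\subsection{Privacy}

Let the dataset $X'$ contain a record $x$, and let $X$ be obtained by replacing it with the null record $(0,0)$, which never acts. We condition on the indices $I^*$. An \emph{$x$-action} is the insertion of $x$ or a halving of its spring.

A history on $X'$ lists the actions, with their marks, and the published vectors. Deleting the $x$-actions gives a history on $X$. Primed symbols refer to the state on $X'$, and unprimed symbols to the state on $X$ after the shortened history. \emph{Regularity always refers to $X'$.} The two states have the same snapshot, and the springs other than that of $x$ have the same $v_j$ and $w_j$ in both.

Within a round, put $e=\theta'-\theta$. If $x$ has a spring, let $q=\sqrt{w_x}g_x$ and $\nu=\sqrt{w_x}v_x(\theta')$. Otherwise let $q=0$ and $\nu=0$. Then $H'=H+qq^\top$. Lemma~\ref{lem:inv} gives, on regular histories,
\[
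|\nu|\le1,\qquad \tau_x:=q^\top H^{-1}q=O(\tau).
\]
An \emph{event} is an insertion or halving that is not an $x$-action. Its vector $p$ is $g$ for an insertion, and $\sqrt{w_j}g_j$ for a halving. In the state just before the event, define
\[
\kappa=p^\top H^{-1}q,\qquad \psi=\ip pe .
\]

\begin{lemma}[Influence telescopes]\label{lem:tele}
Along a regular history of a round, we always have $\|e\|_H^2=O(B^2\tau)$, and
\[
\sum_{\text{events}}\kappa^2=O(B\tau),\qquad \sum_{\text{events}}\psi^2=O(B^2\tau).
\]
\end{lemma}
\begin{proof}
A halving event increases $w_x\Lambda_x$ by
\[
\frac{(q^\top H'^{-1}p)^2}{2-p^\top H'^{-1}p}\ge\frac{\kappa^2}{2(1+\tau_x)^2}\ge\frac{\kappa^2}4 .
\]
At each of the $B+1$ possible levels of $x$, these increases sum to at most $400\tau$. So $\sum\kappa^2=O(B\tau)$ over the halving events.

The quantity $\tau_x$ is at most $2\tau$ when $x$ is inserted. Afterwards it increases only at halving events, by at most $\kappa^2$ each time. An insertion event decreases it by $\kappa^2/(1+p^\top H^{-1}p)\ge\kappa^2/2$. Since $\tau_x\ge0$, we get $\sum\kappa^2=O(B\tau)$ over the insertion events too.

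Now define
\[
\phi=He+\nu q=H'\theta'-H\theta+w_xv_x(0)g_x,\qquad \Phi=\phi^\top H^{-1}\phi .
\]
At an event, write $\pi=p^\top H^{-1}\phi=\psi+\nu\kappa$. We track $\Phi$, which starts at $0$.

\emph{Insertion event.} Both $H\theta$ and $H'\theta'$ increase by $(1-v(0))g$. So $\phi$ is unchanged, and $\Phi$ decreases by $\pi^2/(1+p^\top H^{-1}p)\ge\pi^2/2$.

\emph{Halving event.} Here $H_+=H-\frac12pp^\top$, while $e$, $\nu$ and $q$ are unchanged. Thus $\phi_+=H_+H^{-1}\phi+\frac12\nu\kappa p$. Using $p^\top H_+^{-1}p\le2$,
\[
\Phi_+=\Phi-\tfrac12\pi^2+\nu\kappa\pi+\tfrac14\nu^2\kappa^2p^\top H_+^{-1}p\le\Phi-\tfrac14\pi^2+2\kappa^2 .
\]

\emph{Other actions.} These leave $H$ unchanged and add a vector to $\phi$. A tick adds $-\frac cMz_xa_x$ while $x$ is unspent, and nothing afterwards. While $x$ is unspent we have $H=H'$, and at a tick $\chi_x\le2$. So this vector has $H^{-1}$-norm at most $2\sqrt\tau/(\eta M)$. The insertion of $x$ adds $g_x$, and each of its at most $B$ halvings adds $-\nu q/2$. Each of these has norm $O(\sqrt\tau)$. The norms of all the added vectors therefore sum to $O(B\sqrt\tau)$.

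Let $\Phi^*$ be the maximum of $\Phi$ over the history. Adding a vector of norm $y$ increases $\Phi$ by at most $2y\sqrt{\Phi^*}$. So at every time,
\[
\Phi+\tfrac14\sum\pi^2\le O(B\sqrt\tau)\sqrt{\Phi^*}+O(B\tau).
\]
This gives $\Phi^*=O(B^2\tau)$ and $\sum\pi^2=O(B^2\tau)$. The remaining claims follow from $\|e\|_H\le\sqrt\Phi+\sqrt{\tau_x}$ and $|\psi|\le|\pi|+|\kappa|$.
\end{proof}

We next compare the weights in the two states. Call an insertion \emph{outlying} if its mark is not central in the primed state. Write a published vector as $\theta'+(b/\sqrt\tau)\,o$, and call it outlying if
\[
|\ip qo|>B\sqrt{\tau_x}\qquad\text{or}\qquad|\ip{He}o|>B\|e\|_H .
\]
Consider an action that is not an $x$-action, or a publication. If it is not outlying, let $\Delta$ be the logarithm of its unprimed weight or density divided by its primed one. For outlying outcomes and for $x$-actions, let $\Delta=0$.

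\begin{lemma}[Total leakage]\label{lem:leak}
Along a regular history of a round followed by one arbitrary step, $\sum\Delta^2=O(B^8\tau)$. After a regular history, outlying insertions other than $x$-actions carry at most an $e^{-2B}$ fraction of the weight of all actions other than $x$-actions, in either state. A publication is outlying with probability at most $e^{-2B}$, in either state.
\end{lemma}
\begin{proof}
A tick has $\Delta=0$. A halt has $|\Delta|\le\lambda/N\le B^2\tau$, and occurs at most once.

\paragraph{Insertions.} Let the mark be central in the primed state. Then $\tau/2\le p^\top H^{-1}p\le3\tau$, so $|\kappa|=O(\tau)$. By the Sherman--Morrison formula,
\[
\frac{h_i'^2}{h_i^2}=1-\frac{\kappa^2}{(1+\tau_x)\,p^\top H^{-1}p},
\qquad\text{so}\qquad
0\le\log\frac{h_i}{h_i'}=O(\kappa^2/\tau)=O(|\kappa|).
\]
The standardized coordinates of the mark in the two states satisfy
\[
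\xi_1'=\frac{h_i}{h_i'}\xi_1-\frac{\ip{a_i}e}{bh_i'},\qquad \xi_2'=\xi_2+\frac1b\log\frac{h_i}{h_i'} .
\]
They differ by $O(B^2(|\psi|+|\kappa|))$, which is at most $1$. Hence $|\log(d\mu_i/d\mu_i')|=O(B^3(|\psi|+|\kappa|))$. The other factor in the weight of a cut depends only on the mark. The other factor in the weight of a guard contributes at most $\lambda\log(h_i/h_i')$. By Lemma~\ref{lem:tele}, insertions contribute $O(B^8\tau)$ to $\sum\Delta^2$.

For every unspent record, $h_i/h_i'=1+O(\tau)$ and $|\ip{a_i}e|/h_i'=O(\sqrt\tau\|e\|_H)$. The displayed formulas then show that an outlying mark has $\max\{|\xi_1|,|\xi_2|\}>B/2$ in the unprimed state. The bound on the weight of outlying insertions follows from Gaussian tails, as in Lemma~\ref{lem:reg}.

\paragraph{Halvings.} For a halving of $j\ne x$, we have $\Delta=\lambda(E_j-E_j')$. The stretch terms of $E_j$ and $E_j'$ differ by $O(|\psi|)$. For the ledgers, sum over the earlier halvings since $j$ was inserted, and define
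\[
\Xi=w_j\sum_{\text{halvings of }x}\ip{g_j}{r'}^2,\qquad
U^2=w_j\sum_{\text{halving events}}\ip{g_j}{r-r'}^2 .
\]
Here $w_j$ is the current weight. The triangle inequality in $\ell_2$ and $w_j\Lambda_j'\le400\tau$ give
\[
w_j|\Lambda_j-\Lambda_j'|\le\Xi+40\sqrt\tau\,U+U^2 .
\]

At a halving event, $\|H'^{-1}p-H^{-1}p\|_H\le\sqrt{\tau_x}|\kappa|$. The numbers $p^\top H'^{-1}p$ and $p^\top H^{-1}p$ lie in $[0,1]$ and differ by at most $\kappa^2\le\sqrt{\tau_x}|\kappa|$. Since $\|H^{-1}p\|_H\le1$, it follows that $\|r-r'\|_H^2=O(\tau\kappa^2)$.

Now sum $U^2$ over all halving events, and fix an earlier halving event that contributes to these terms. The weights of a spring at its later halvings sum to at most twice its weight at that earlier time. So the earlier event contributes at most
\[
2\sum_{l\ne x}w_l\ip{g_l}{r-r'}^2\le2\|r-r'\|_H^2 .
\]
By Lemma~\ref{lem:tele}, $\sum U^2=O(B\tau^2)$.

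The spring of $x$ is halved at most $B$ times, each time with $\|r'\|_{H'}^2\le400\tau$. The same summation gives $\sum\Xi=O(B\tau)$. By Cauchy--Schwarz and Lemma~\ref{lem:inv}, each single $\Xi$ is $O(B\tau^2)$. Altogether,
\[
\sum_{\text{halving events}}(E_j-E_j')^2=O\Big(\sum\psi^2+\frac{\sum\Xi^2}{\tau^2}+\frac{\sum U^2}\tau+\frac{\sum U^4}{\tau^2}\Big)=O(B^2\tau).
\]
So halvings contribute $O(B^6\tau)$ to $\sum\Delta^2$.

\paragraph{Publication.} Put $\tilde e=(\sqrt\tau/b)\,e$, and note that $\sqrt\tau/b\le1$. The vector $o$ has law $\mathcal N(0,H'^{-1})$ in the primed state, and $\mathcal N(-\tilde e,H^{-1})$ in the unprimed state. The logarithm of the density ratio is
\[
-\tfrac12\log(1+\tau_x)+\tfrac12\ip qo^2-\ip{H\tilde e}o-\tfrac12\|\tilde e\|_H^2 .
\]
This is $O(B^2\sqrt\tau)$ in absolute value unless $o$ is outlying. Under either law, the variables $\ip qo$ and $\ip{He}o$ have mean and standard deviation at most $\sqrt{\tau_x}$ and $\|e\|_H$, respectively. So $o$ is outlying with probability at most $e^{-2B}$.

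\paragraph{The last step.} The last step need not be regular, but the state before it is reached by a regular history. If it is an event that is not outlying, then $|\psi|\le\|e\|_H$ and $|\kappa|\le\sqrt{\tau_x}$ by Cauchy--Schwarz. The bounds above on a single $U^2$ and $\Xi$ also hold. So this step adds $O(B^8\tau)$.
\end{proof}

\begin{lemma}\label{lem:priv}
The sequences of vectors published on $X$ and on $X'$ are $(\eps/4,\delta/4)$-close.
\end{lemma}
\begin{proof}
Let $P'$ be the law of the whole history on $X'$. Define another law $Q$ on such histories. At each step, the $x$-actions have the same probabilities as under $P'$. The remaining probability is divided among the other actions in proportion to their \emph{unprimed} weights. Publications use the unprimed Gaussian. Under $Q$, every step that is not an $x$-action is drawn exactly as on $X$, given the shortened history. So the published vectors have the same law under $Q$ as on $X$.

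Let $\tilde Q$ be the tilt of $P'$ in which $\Omega$ is the set of outcomes other than $x$-actions. Use the function $\Delta$ of Lemma~\ref{lem:leak} up to and including the first irregular action, and $0$ afterwards. There are at most $B^2$ rounds, so on every path
\[
\sum\Delta^2=O(B^{10}\tau)=O(\eps^2B^{-3}).
\]
By Lemma~\ref{lem:tilt}, $P'$ and $\tilde Q$ are $(\eps/4,e^{-B})$-close. With Lemma~\ref{lem:reg}, this shows that $\tilde Q$ takes an irregular action with probability at most $3e^{-B/25}$.

After a regular history, $\tilde Q$ and $Q$ use the same weights except on outlying outcomes. By Lemma~\ref{lem:leak}, their next steps are within total variation distance $e^{-B}$. Coupling the steps shows that $\tilde Q$ and $Q$ are within distance $3e^{-B/25}+e^{B/100}e^{-B}$. Hence $P'$ and $Q$ are $(\eps/4,e^{-B/50})$-close, and $e^{-B/50}\le\delta/4$.
\end{proof}

\subsection{Proof of the Main Theorem (Theorem~\ref{thm:main})}\label{sec:proof}

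Replacing one record amounts to two applications of Lemma~\ref{lem:priv}. So the list of published vectors is $(\eps/2,\delta)$-DP. It remains to select one.

For a published $\theta$ and an integer $y\ge0$, let $k(\theta,y)$ be the least number of records whose deletion makes the total loss of $\theta$ at most $y$. This number changes by at most $1$ when a record is replaced. Run a binary search over $y\in\{0,\dots,\lceil nR\rceil+1\}$. A probe $y$ \emph{passes} if, for some published $\theta$, the value $k(\theta,y)$ plus fresh Laplace noise is at most $3K_0/2$. Output a vector that passed at the smallest passing probe, or $0$ if there is none. There are $O(B^3)$ noisy values, so noise of scale $O(B^3/\eps)$ makes this step $(\eps/2,0)$-DP. By composition, the algorithm is $(\eps,\delta)$-DP.

With probability $1-\beta/4$, all the noise terms are $O(B^4/\eps)\le K_0/2$ in absolute value. Suppose also that the conclusion of Corollary~\ref{cor:util} holds. Then every probe $y\ge\OPT+1$ passes, so the search ends at some $y<\OPT+2$. The output satisfies $k(\hat\theta,y)\le2K_0=K$, that is, $F^{(K)}(\hat\theta)\le\OPT+2$. The running time is bounded in Appendix~\ref{app:time}. \qed

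\section{Private Learning and Estimation}

\subsection{Distribution-Free Learning}

\begin{proof}[Proof of Corollary~\ref{cor:learn}]
Apply Theorem~\ref{thm:main} with $\gamma=\min\{h,1\}/2$. Each discarded record has clipped loss at most $h$, so
\[
\sum_i\min\{f_i(\hat\theta),h\}\le F(\theta^*)+(K+1)h .
\]
By Bernstein's inequality, $F(\theta^*)/n\le r^*+\tO(\sqrt{r^*h/n}+h/n)$ with probability $1-\beta$.

For a fixed record and threshold $y$, the set $\{\theta:f(\theta)>y\}$ is a union of at most two halfspaces. So the functions $\min\{f(\theta),h\}$, indexed by $\theta$, have pseudo-dimension $O(d)$. We use the relative deviation bound for such classes~\cite{LLS01}. With probability $1-\beta$, every function in the class with mean $r$ has empirical mean within $O(\sqrt{rhd'/n}+hd'/n)$ of $r$, where $d'=d\log n+\log(1/\beta)$. Combining the three inequalities and rescaling $\beta$ gives the first claim.

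For the second, run the algorithm with privacy parameters $(1/2,\delta)$ on a uniformly random set of $\lfloor\eps n\rfloor$ records. This is $(\eps,\delta)$-DP by amplification by subsampling~\cite{BBG18}.
\end{proof}

\subsection{Estimation under Resilience}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
We maintain a public vector $\theta$ and a number $U$ with $\mathcal E(\theta)\le U$. Start with $\theta=0$ and $U=nR$. While $U\ge32\alpha$, we will halve $U$ with one call to Theorem~\ref{thm:main}. Divide $\eps$, $\delta$ and $\beta$ evenly among these logarithmically many calls, and let $K$ bound the number of records discarded by each.

Put $h=U/(16K)$. Apply Theorem~\ref{thm:main}, with radius $nR$ and $\gamma=\min\{U/16,1/2\}$, to the losses
\[
\tilde f_i=\max\{f_i-f_i(\theta)+h,\,0\}.
\]
These are nonnegative, convex and $1$-Lipschitz functions of the prediction, and each depends on only one record.

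Let $y_i=f_i(\theta)-f_i(\theta^*)$. By resilience, $\sum_{i\in\mathcal T}|y_i|\le U/16=Kh$ whenever $|\mathcal T|\le K$. So fewer than $K$ records have $y_i>h$, and
\[
\sum_i\tilde f_i(\theta^*)=\sum_i(h-y_i)+\sum_i\max\{y_i-h,0\}\le nh-\mathcal E(\theta)+Kh .
\]
This is at most $n\cdot nR$, as Theorem~\ref{thm:main} requires. The call returns $\hat\theta$ such that, for some set $\mathcal T$ of at most $K$ records,
\[
\sum_{i\notin\mathcal T}\big(f_i(\hat\theta)-f_i(\theta)\big)\le-\mathcal E(\theta)+2Kh+\gamma .
\]
By resilience at $\hat\theta$ and at $\theta$, the same sum over $\mathcal T$ is at most $\mathcal E(\hat\theta)/32+\alpha+U/16$. Adding the two sums gives $\frac{31}{32}\mathcal E(\hat\theta)\le\frac9{32}U$. Hence $\mathcal E(\hat\theta)\le U/2$, and we continue with $\hat\theta$ and $U/2$.
\end{proof}

\begin{corollary}[Fast rate]\label{cor:fast}
Let the $a_i$ be i.i.d.\ with invertible second-moment matrix $\Sigma$, and let $\ip{a_i}v$ be $O(\|v\|_\Sigma)$-subgaussian for every $v$. Let $\mu\in(0,1]$ be given, and suppose $n\ge\tO(d/(\mu\eps^2))$. There is a polynomial-time $(\eps,\delta)$-DP algorithm for which the following holds with probability $1-\beta$. If the empirical minimizer has $\|\theta^*\|\le R$, and
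\[
\mathcal E(\theta)\ge\mu n\min\{\|\theta-\theta^*\|_\Sigma,\ \|\theta-\theta^*\|_\Sigma^2\}\qquad\text{for all }\theta,
\]
then $\|\hat\theta-\theta^*\|_\Sigma\le\tO(d/(\mu\eps^2n))$.
\end{corollary}
\begin{proof}
Take a union bound over sets of at most $K$ records, over their signs, and over a $1/2$-net of the unit sphere of $\|\cdot\|_\Sigma$. Since $K\ge d+\log(1/\beta)$, with probability $1-\beta/2$ we have
\[
\sum_{i\in\mathcal T}|\ip{a_i}v|\le K'\|v\|_\Sigma\qquad\text{for all $v$ and all $|\mathcal T|\le K$},
\]
where $K'=O(K\sqrt{\log n})$. The assumption on $n$ gives $K'\le\mu n/32$. So for all $t\ge0$,
\[
K't\le\frac{\mu n}{32}\min\{t,t^2\}+\frac{8K'^2}{\mu n}.
\]
The losses are $1$-Lipschitz, so the dataset is $(K,\alpha)$-resilient with $\alpha=8K'^2/(\mu n)$. Theorem~\ref{thm:res} gives $\mathcal E(\hat\theta)\le32\alpha$, and the growth condition turns this into $\|\hat\theta-\theta^*\|_\Sigma\le16K'/(\mu n)$.
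\end{proof}

\begin{thebibliography}{KMMST25}\small
\bibitem[ABL21]{ABL21} M. Avella-Medina, C. Bradshaw, P.-L. Loh. Differentially private inference via noisy optimization. arXiv:2103.11003.
\bibitem[ABMT25]{ABMT25} P. Anderson, A. Bakshi, M. Majid, S. Tiegel. Sample-optimal private regression in polynomial time. arXiv:2503.24321.
\bibitem[AUZ23]{AUZ23} H. Asi, J. Ullman, L. Zakynthinou. From robustness to privacy and back. ICML 2023.
\bibitem[BBG18]{BBG18} B. Balle, G. Barthe, M. Gaboardi. Privacy amplification by subsampling: tight analyses via couplings and divergences. NeurIPS 2018.
\bibitem[BHH+24]{BHH24} G. Brown, J. Hayase, S. Hopkins, W. Kong, X. Liu, S. Oh, J. Perdomo, A. Smith. Insufficient statistics perturbation: stable estimators for private least squares. COLT 2024.
\bibitem[BHS23]{BHS23} G. Brown, S. Hopkins, A. Smith. Fast, sample-efficient, affine-invariant private mean and covariance estimation for subgaussian distributions. COLT 2023.
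\bibitem[BST14]{BST14} R. Bassily, A. Smith, A. Thakurta. Private empirical risk minimization: efficient algorithms and tight error bounds. FOCS 2014.
\bibitem[CLRS25]{CLRS25} F. Chen, J. Li, A. Rakhlin, D. Simchi-Levi. Beyond covariance matrix: the statistical complexity of private linear regression. arXiv:2502.13115.
\bibitem[CMS11]{CMS11} K. Chaudhuri, C. Monteleoni, A. Sarwate. Differentially private empirical risk minimization. JMLR, 2011.
\bibitem[CWZ20]{CWZ20} T. Cai, Y. Wang, L. Zhang. The cost of privacy in generalized linear models: algorithms and minimax lower bounds. arXiv:2011.03900.
\bibitem[DMNS06]{DMNS06} C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.
\bibitem[ENNV25]{ENNV25} A. Ene, H. L. Nguyen, T. D. Nguyen, A. Vladu. Solving linear programs with differential privacy. arXiv:2507.10946.
\bibitem[FZ21]{FZ21} V. Feldman, T. Zrnic. Individual privacy accounting via a R\'enyi filter. NeurIPS 2021.
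\bibitem[GLM+10]{GLMRT10} A. Gupta, K. Ligett, F. McSherry, A. Roth, K. Talwar. Differentially private combinatorial optimization. SODA 2010.
\bibitem[HAK07]{HAK07} E. Hazan, A. Agarwal, S. Kale. Logarithmic regret algorithms for online convex optimization. Machine Learning, 2007.
\bibitem[HKMN23]{HKMN23} S. Hopkins, G. Kamath, M. Majid, S. Narayanan. Robustness implies privacy in statistical estimation. STOC 2023.
\bibitem[Imp26]{Perc26} An improved rescaled perceptron algorithm for differentially private linear programming. arXiv:2612.27201.
\bibitem[JLSW20]{JLSW20} H. Jiang, Y. T. Lee, Z. Song, S. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. STOC 2020.
\bibitem[JT14]{JT14} P. Jain, A. Thakurta. (Near) dimension independent risk bounds for differentially private learning. ICML 2014.
\bibitem[JZ13]{JZ13} R. Johnson, T. Zhang. Accelerating stochastic gradient descent using predictive variance reduction. NeurIPS 2013.
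\bibitem[KDH23]{KDH23} R. Kuditipudi, J. Duchi, S. Haque. A pretty fast algorithm for adaptive private mean estimation. COLT 2023.
\bibitem[KMM+25]{KMMST25} H. Kaplan, Y. Mansour, S. Moran, U. Stemmer, N. Tur. On differentially private linear algebra. STOC 2025.
\bibitem[KMS21]{KMS21} H. Kaplan, Y. Mansour, U. Stemmer. The sparse vector technique, revisited. COLT 2021.
\bibitem[LJK+23]{LJK23} X. Liu, P. Jain, W. Kong, S. Oh, A. Suggala. Near optimal private and robust linear regression. 2023.
\bibitem[LLS01]{LLS01} Y. Li, P. Long, A. Srinivasan. Improved bounds on the sample complexity of learning. JCSS, 2001.
\bibitem[MKFI22]{MKFI22} J. Milionis, A. Kalavasis, D. Fotakis, S. Ioannidis. Differentially private regression with unbounded covariates. arXiv:2202.11199.
\bibitem[MT07]{MT07} F. McSherry, K. Talwar. Mechanism design via differential privacy. FOCS 2007.
\bibitem[Opt26]{Quad26} Optimal oracle complexity across all dimensions with quadratic work per iteration. arXiv:2612.37288.
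\bibitem[SCV18]{SCV18} J. Steinhardt, M. Charikar, G. Valiant. Resilience: a criterion for learning in the presence of arbitrary outliers. ITCS 2018.
\bibitem[Vai96]{Vai96} P. Vaidya. A new algorithm for minimizing convex functions over convex sets. Mathematical Programming, 1996.
\bibitem[VTJ22]{VTJ22} P. Varshney, A. Thakurta, P. Jain. (Nearly) optimal private linear regression via adaptive clipping. COLT 2022.
\end{thebibliography}

\appendix

\section{Lower Bound}

The following is a standard application of group privacy.

\begin{proposition}\label{prop:lb}
Let $\eps\le1$, $\delta\le\eps/200$, $\gamma<1/2$, $R\ge\sqrt d$ and $n\ge d\lceil1/\eps\rceil$. Suppose an $(\eps,\delta)$-DP algorithm achieves $F^{(K)}(\hat\theta)\le\gamma$ with probability $0.99$ on every dataset with $\OPT=0$. Then $K\ge d/(20\eps)$.
\end{proposition}
\begin{proof}
Let $m=\lceil1/\eps\rceil$ and draw $y$ uniformly from $\{0,1\}^d$. For each coordinate $j$, include $m$ records whose covariate is the $j$-th basis vector and whose loss is $|u-y_j|$. Pad with null records. Then $\OPT=0$.

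Round each $\hat\theta_j$ to the nearer of $0$ and $1$. Condition on the other coordinates of $y$, and let $p_0$ and $p_1$ be the probabilities that coordinate $j$ is rounded wrongly when $y_j=0$ and when $y_j=1$. Group privacy gives $1-p_1\le e^2(p_0+m\delta)$, so $p_0+p_1\ge1/8$. Hence at least $d/16$ coordinates are wrong in expectation.

All $m$ records of a wrong coordinate have loss at least $1/2$ and must be discarded. So $d/16\le K/m+d/100$, which gives the claim.
\end{proof}

\section{Running Time}\label{app:time}

A run has $\mathrm{poly}(n,B)$ steps. Each step needs basic linear algebra and one draw from the weights in Algorithm~\ref{alg:round}. All weights other than those of the cuts are explicit.

The weight of a cut is a product of two measures. One is a log-normal law in $s$ multiplied by $s$, which is explicit. The other is a Gaussian law in $u$ multiplied by $|\ell_i'(u)-z_i|$. The function $\ell_i'-z_i$ is monotone, with values in $[-2,2]$. By bisection on the Gaussian quantile, locate its crossings of the values $\pm2^{-k}$, for $0\le k\le2B$, to within Gaussian mass $2^{-2B}$. This gives a step function with $O(B)$ pieces that dominates $|\ell_i'-z_i|$. Its Gaussian integral is at most twice the true one plus $O(B2^{-2B})$.

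Replace the weights of the cuts by these upper bounds. The new total weight is at most twice the true total plus $1$, and the true total is at least $1$. So rejection sampling draws the next action exactly, using at most $3$ attempts in expectation.

\end{document}
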